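\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\CPICo}{\mathrm{C_{PIC1}}}
\newcommand{\CPICt}{\mathrm{C_{PIC2}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ent}{\mathcal{S}}

\begin{document}

\title{Positively curved manifolds with no Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 9$ we construct a smooth complete metric of positive sectional curvature on $\R^n$, uniformly equivalent to the Euclidean metric, from which no complete Ricci flow starts, for however short a time. Nothing is assumed about the curvature of the flow. The obstruction is the stable homotopy class of the quaternionic Hopf map. The method also gives non-existence in every dimension $n\geq 3$, and under positive Ricci curvature in every dimension $n\geq 4$. In the other direction, we prove that a complete Ricci flow starts from every complete weakly PIC1 manifold of non-negative sectional curvature, with no curvature bound and no non-collapsing hypothesis.
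\end{abstract}

\maketitle

\section{Introduction}

Shi's construction of Ricci flow on a complete non-compact manifold \cite{Shi} requires the initial curvature to be bounded. Cabezas-Rivas and Wilking showed that a sign on the curvature can replace the bound.

\begin{thm}[\cite{CRW}]\label{CRW_thm}
Every complete metric of non-negative complex sectional curvature is the initial metric of a complete Ricci flow.
\end{thm}

Here and below, a \emph{complete Ricci flow} is a solution of $\partial_tg=-2\Ric$ that is smooth on $M\times[0,T]$ for some $T>0$, with every $g(t)$ complete. Manifolds are connected.

This paper asks how much positivity is really needed. To describe the possibilities, extend an algebraic curvature tensor $R$ and the inner product $(\cdot,\cdot)$ of $\R^n$ complex linearly to $\mathbb{C}^n$. A complex two-plane with unitary basis $v,w$ has complex sectional curvature $R(v,w,\bar v,\bar w)$, and $\CPICt$ denotes the cone of tensors for which all these numbers are non-negative. Two smaller families of planes are of particular interest. The real planes give the usual sectional curvature. The \emph{PIC1 sections} are the planes with a basis satisfying $(v,v)=(v,w)=0$, and non-negativity on them defines the cone $\CPICo$. A metric $g$ is \emph{weakly PIC1} if its curvature tensor $R_g$ lies in $\CPICo$ everywhere. This implies $\Ric\geq0$, and is equivalent to it when $n=3$. We write $I$ for the curvature tensor of the unit sphere.

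Our main result is that the real planes do not suffice, even when their curvature is strictly positive and there is no collapsing at any scale.

\begin{thm}[Main theorem]\label{main_thm}
For every $n\geq 9$ there is a smooth metric $g_0$ on $\R^n$ such that
\begin{enumerate}
\item[(a)] $g_0$ has positive sectional curvature;
\item[(b)] $C^{-1}g_{\R^n}\leq g_0\leq Cg_{\R^n}$ for some $C<\infty$;
\item[(c)] there is no complete Ricci flow with $g(0)=g_0$.
\end{enumerate}
\end{thm}

By (b), the metric is complete and has Euclidean volume growth. Once the PIC1 sections are included as well, existence is restored, and collapsing does no harm.

\begin{thm}\label{exist_thm}
Let $(M^n,g_0)$, $n\geq4$, be complete, non-compact and weakly PIC1, with non-negative sectional curvature. Then there is a complete Ricci flow with $g(0)=g_0$ and $R_{g(t)}\in\CPICo$ for all $t$.
\end{thm}

The hypotheses of Theorem \ref{exist_thm} follow from $R_{g_0}\in\CPICt$, so it extends the existence statement of Theorem \ref{CRW_thm}. It also lies at the borderline of the theory of Lee and Topping \cite{LT}, who constructed a complete Ricci flow from any complete non-compact manifold with $\scal\geq0$ and
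\begin{equation}\label{pinch}
R_{g_0}-\e\,\scal(R_{g_0})\cdot I\in\CPICo
\end{equation}
for some $\e>0$. Deruelle, Lee, Schulze, Simon and Topping \cite{DLSST} have since shown that all such manifolds are flat. Topping has conjectured \cite{ToppingPIC1} that a complete flow still exists when $\e=0$. This is known when the volumes of unit balls are bounded below \cite{ST2,Hochard,Lai}; see \cite{Lai3D,ChauMartens} for further work in dimension three. Theorem \ref{exist_thm} confirms the conjecture for non-negatively curved manifolds. The next theorem shows that in the conjecture one can neither take $\e<0$ nor, for $n\geq4$, replace PIC1 by positive Ricci or isotropic curvature.

\begin{thm}\label{low_thm}
Each of the following classes contains a smooth complete metric from which no complete Ricci flow starts.
\begin{enumerate}
\item[(a)] For $n\geq3$ and any $\e<0$, the metrics on $\R^n$ with $\scal>0$ that satisfy \eqref{pinch}. For $n\geq4$ one can require in addition that the isotropic curvature be bounded below by a positive multiple of $\scal$.
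\item[(b)] For $n\geq 4$, the metrics of positive Ricci curvature on $\R^{n-2}\times S^2$.
\end{enumerate}
\end{thm}

On surfaces a complete flow always exists \cite{GT}. In higher dimensions it has long been expected that a sequence of ever thinner necks prevents the flow from starting; see \cite{ToppingICM}. Part (a) is a statement of this kind, for which we do not know of an earlier proof. The difficulty is that high curvature alone does not force a singularity. A thin region can be swallowed by a rapidly moving cap before it has time to pinch, and Theorem \ref{CRW_thm} shows that this does happen.

Our strategy is to find a topological reason why the thin region cannot be swallowed. We take a Lipschitz map $F$ from the manifold to $\R^m$ and evolve it by the heat equation along a hypothetical Ricci flow. If the initial scalar curvature is large near $F^{-1}(0)$, a barrier shows that the zeros of the evolving map must quickly disappear. If $F$ is homotopically non-trivial on the boundary of a compact domain, they cannot disappear from that domain. This gives the upper bound for the existence time in Theorem \ref{lifespan}. For Theorem \ref{main_thm} the map is a suspension of the Hopf map $S^7\to S^4$. The metric is modelled on a narrow cone over a seven-sphere with very small Hopf fibres, whose tip is rounded off more and more sharply at a sequence of places going to infinity.

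\begin{rem}
We do not settle Topping's conjecture without the hypothesis on sectional curvature, which enters twice in Section \ref{exist_sect}. Nor do we know whether Theorem \ref{main_thm} holds for $4\leq n\leq 8$.
\end{rem}

Bamler, Cabezas-Rivas and Wilking \cite{BCRW} proved that on closed manifolds a lower PIC1 bound and a lower bound for the volume of unit balls give a uniform existence time. Our construction shows that this fails under a lower sectional curvature bound.

\begin{cor}\label{closed_cor}
There is a sequence of metrics of non-negative sectional curvature on $S^8$, uniformly equivalent to the round metric, whose Ricci flows have maximal existence times tending to zero.
\end{cor}

To treat arbitrary complete flows we need Perelman's pseudolocality theorem \cite{Perelman} without the assumption of bounded curvature. Following a partial result of Cheng and Zhang \cite{ChengZhang}, pseudolocality for complete flows was recently obtained by Huang and Peng \cite{HuangPeng}. Proposition \ref{pseudo} should be regarded as a version of their result, and we claim no priority for it. We include a proof of the form that we use. The use of heat flows as coordinates on a Ricci flow is in the spirit of Bamler's work \cite{Bamler}, and our barrier is of the type introduced by Souplet and Weissler \cite{SW} for semilinear heat equations. The proof of Theorem \ref{exist_thm} begins, as in \cite{CRW}, by doubling convex sets. Its new ingredient is a proof of completeness that does not require the sign of the sectional curvature to be preserved.

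\section{Heat flow on complete Ricci flows}\label{heat_sect}

In this section $(M^n,g(t))$, $t\in[0,T]$, is a complete Ricci flow with $n\geq 3$. We write $d_t$ and $B_t$ for distances and balls, and $\Box=\partial_t-\Delta_{g(t)}$. Nearby time slices are uniformly comparable on compact sets, so the sets $\{(y,t):d_t(x,y)\leq A\}$ are compact. Differential inequalities involving the distance function are meant in the sense of barriers and of distributions.

\begin{lma}\label{distance}
Suppose $a\geq1$ and $|R_{g(t)}|\leq a/t$ on $B_t(x,\sqrt t)$ for all $t\in(0,T]$. Then there is a continuous function $\rho_x$ on $M\times[0,T]$ with
$$\Box\rho_x\geq0,\qquad |\nabla\rho_x|\leq1,\qquad d_t(x,\cdot)\leq\rho_x\leq d_t(x,\cdot)+C(n)a\sqrt t.$$
\end{lma}

\begin{proof}
By \cite[Lemma 8.3(a)]{Perelman}, $\Box d_t(x,\cdot)\geq-C(n)a/\sqrt t$ outside $B_t(x,\sqrt t)$. Let $\eta$ be smooth and convex, with $\eta=2$ on $[0,1]$ and $\eta(s)=s$ for $s\geq3$. Take $\rho_x=\sqrt t\,\eta(d_t(x,\cdot)/\sqrt t)+C'a\sqrt t$ with $C'(n)$ large.
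\end{proof}

By smoothness, every point satisfies the hypothesis for some $a$ depending on the flow. Composing $\rho_x/A$ with a fixed non-increasing cut-off function, we obtain compactly supported functions $\phi_A$ on $M\times[0,T]$ that increase to $1$ as $A\to\infty$ and satisfy
\begin{equation}\label{cutoff}
\Box\phi_A\leq CA^{-2},\qquad|\nabla\phi_A|^2\leq CA^{-2}\phi_A.
\end{equation}
Let $P_{s,t}$, for $s\leq t$, be the minimal heat propagator, that is, the limit of the Dirichlet propagators of an exhaustion of $M$. By minimality, $P_{s,t}V(s)\leq V(t)$ whenever $V\geq0$ and $\Box V\geq0$. The next lemma collects some standard consequences of \eqref{cutoff}; its last part is the argument of Chen \cite{Chen}.

\begin{lma}\label{max_lem}
The following hold on $M\times[s,T]$.
\begin{enumerate}
\item[(i)] $P_{s,t}1=1$. If $Y$ is smooth and bounded above with $\Box Y\leq0$, then $Y(t)\leq P_{s,t}Y(s)$.
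\item[(ii)] If $h_0$ is smooth and bounded with $|\nabla h_0|\leq L$, then $|\nabla P_{s,t}h_0|\leq L$.
\item[(iii)] If $Y$ is smooth, $Y(s)$ is bounded above and $\Box Y\leq C-cY^2$ with $c>0$, then $Y$ is bounded above. In particular, lower bounds for the scalar curvature are preserved.
\end{enumerate}
\end{lma}

\begin{proof}
Subtracting $\e(\rho_x+t)$ shows that the maximum principle holds for subsolutions that are bounded above. Apply this to $1-P_{s,t}1$, and then to $Y-P_{s,t}\max\{Y(s),-k\}$ with $k\to\infty$, to obtain (i).

For $h=P_{s,t}h_0$ we have $\Box|\nabla h|^2=-2|\nabla^2h|^2$ and $\Box h^2=-2|\nabla h|^2$. By \eqref{cutoff}, $\phi_A|\nabla h|^2+C'A^{-2}h^2$ is a bounded subsolution. Letting $A\to\infty$ gives (ii).

At a positive maximum of $\phi_AY$ later than time $s$ we have
$$0\leq\phi_A(C-cY^2)+C'A^{-2}Y,$$
which bounds $\phi_AY$ independently of $A\geq1$. Finally, $Y=-\scal$ satisfies $\Box Y\leq-\frac2nY^2$, so it is bounded above and (i) applies to it.
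\end{proof}

For a probability density $w$ on $(M,g)$ and $\sigma>0$, recall Perelman's functionals
\begin{gather*}
\F=\int\big(4|\nabla\sqrt w|^2+\scal\cdot w\big),\qquad \Ent=-\int w\log w,\\
\W(g,w,\sigma)=\sigma\F+\Ent-\frac n2\log(4\pi\sigma)-n.
\end{gather*}
A \emph{test density} is a probability density that is the square of a smooth compactly supported function. Given a test density $w_1$ at time $t_1$, define $w(t)$ for $t\leq t_1$ by
$$\int h\,w(t)\,dV_{g(t)}=\int (P_{t,t_1}h)\,w_1\,dV_{g(t_1)}.$$
This is the minimal solution of $\partial_tw=-\Delta w+\scal\cdot w$ with $w(t_1)=w_1$. It has unit mass and is positive for $t<t_1$. It is bounded if the scalar curvature is bounded below. The following is proved in Appendix \ref{entropy_app}.

\begin{prop}\label{entropy}
If $\scal_{g(0)}$ is bounded below, then for every $\sigma_1>0$,
$$\W(g(0),w(0),\sigma_1+t_1)\leq\W(g(t_1),w_1,\sigma_1).$$
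\end{prop}

\section{A priori estimates without curvature bounds}\label{apriori_sect}

Our aim in this section is an upper bound for the existence time of a complete Ricci flow. We first need to control the flow at points where the initial metric is almost Euclidean.

\begin{defn}
A point $x$ of a complete manifold $(M^n,g_0)$ is \emph{$\delta$-regular at scale $r$} if $\Ric_{g_0}\geq-\delta r^{-2}$ on $M$, and $B_{g_0}(x,r/\delta)$ lies in a coordinate chart in which $(1+\delta)^{-1}g_{\R^n}\leq g_0\leq(1+\delta)g_{\R^n}$.
\end{defn}

Such a point is also $\delta$-regular at every smaller scale.

\begin{prop}[cf.\ \cite{Perelman,HuangPeng}]\label{pseudo}
For $n\geq3$ there is $\delta\in(0,\frac1n)$ with the following property. If $g(t)$, $t\in[0,T]$, is a complete Ricci flow on $M^n$ and $x$ is $\delta$-regular at scale $1$ for $g(0)$, then
$$|R_{g(t)}|\leq\frac1{\delta t}\quad\text{on }B_t(x,1),\text{ for }0<t\leq\min\{T,\delta^4\}.$$
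\end{prop}

\begin{proof}
Suppose there are counterexamples with $\delta=\delta_k\to0$. We omit the index $k$, and write $o(1)$ for quantities tending to zero with $\delta$. Let $\bar t\leq\delta^4$ be the first time at which the maximum of $t|R_{g(t)}|$ over the closure of $B_t(x,1)$ equals $1/\delta$. On $[0,\bar t\,]$, Lemma \ref{distance} gives a function $\rho_x\leq d_t(x,\cdot)+C\delta$.

We claim that
\begin{equation}\label{local_LS}
\W(g(t_1),w_1,\sigma_1)\geq-o(1)
\end{equation}
uniformly for $t_1\leq\bar t$, $\sigma_1\leq1$ and test densities $w_1$ supported in $B_{t_1}(x,3)$. Write $w_0=w(0)$ and $d=d_0(x,\cdot)$. By Proposition \ref{entropy}, it is enough to estimate $\W(g(0),w_0,\sigma)$ for $\sigma\leq2$. Since $e^{\rho_x+t}$ is a positive supersolution, $\int e^{d}w_0\leq C$. Thus, with $A=1/(2\delta)$,
\begin{equation}\label{tail}
\int_{\{d\geq A\}}(1+d)\,w_0=o(1).
\end{equation}
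The lower Ricci bound provides Lipschitz functions $\chi_j$, $j\geq 0$, with $\sum\chi_j^2=1$, whose gradients and overlap multiplicity are bounded by $C(n)$. We can arrange that $\chi_0=1$ on $B_0(x,A)$, that $\chi_0$ is supported in $B_0(x,2A)$, and that each other $\chi_j$ is supported in a ball $B_0(y_j,1)$. Let $\mu_j$ be the infimum of $\W(g(0),\cdot,\sigma)$ over densities supported in the corresponding ball, and let $m_j=\int\chi_j^2w_0$. Apply the definition of $\mu_j$ to $\chi_j^2w_0/m_j$, multiply by $m_j$, use $m_j\log m_j\leq0$ and sum. This gives
\begin{equation}\label{partition}
\W(g(0),w_0,\sigma)\geq\sum_jm_j\mu_j-C\int_{\{d\geq A\}}w_0.
\end{equation}
On $B_0(x,2A)$ the isoperimetric constant is almost Euclidean and $\scal\geq-n\delta$. Symmetrisation and the Euclidean logarithmic Sobolev inequality therefore give $\mu_0\geq-o(1)$. For $j\geq1$, put $V_j=\Vol\, B_0(y_j,1)$. Functions supported in this ball satisfy the Sobolev inequality \cite{SC}
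$$\|\psi\|_{2n/(n-2)}^2\leq CV_j^{-2/n}\int\big(|\nabla\psi|^2+\psi^2\big).$$
By Jensen's inequality and volume comparison,
$$\mu_j\geq\log V_j-C\geq-C(1+d(y_j)).$$
Now \eqref{local_LS} follows from \eqref{tail} and \eqref{partition}.

Perelman's point selection, in the form \cite[Lemma 5.1]{ST1}, gives $t_1\leq\bar t$ and $z\in B_{t_1}(x,2)$ such that $Q=|R_{g(t_1)}|(z)\geq1/(\delta t_1)$ and
$$|R_{g(t)}|\leq4Q\quad\text{on }B_{t_1}(z,c\delta^{-1}Q^{-1/2})\times[t_1-c\delta^{-1}Q^{-1},t_1].$$
By \eqref{local_LS} and the no local collapsing argument of \cite[\S4]{Perelman}, the pointed manifolds $(M,Qg(t_1),z)$ are non-collapsed. By Shi's estimates they subconverge smoothly to a complete non-flat manifold of bounded curvature. On the limit, $\W\geq0$ for every test density and every $\sigma>0$. Euclidean space is the only complete manifold of bounded curvature with this property \cite[Proposition 4.9]{Wang}, so we have a contradiction.
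\end{proof}

From now on, \emph{regular} means $\delta$-regular for this $\delta(n)$. Let $\Omega\subset M$ be compact with non-empty boundary. We say that a continuous map $F:M\to\R^m$ with no zeros on $\partial\Omega$ is \emph{essential on $\Omega$} if every continuous map $\Omega\to\R^m$ whose boundary values are homotopic in $\R^m\setminus\{0\}$ to those of $F$ has a zero.

\begin{thm}[Lifespan estimate]\label{lifespan}
For $n\geq3$ there is $\Lambda(n)<\infty$ with the following property. Let $(M^n,g_0)$ be complete, let $r>0$, and let $F:M\to\R^m$, $m\leq n$, be $1$-Lipschitz and essential on a compact set $\Omega$. Suppose that
\begin{enumerate}
\item[(i)] every point of $\partial\Omega$ is regular at scale $r$;
\item[(ii)] $|F|\geq2r$ on $\partial\Omega$;
\item[(iii)] $\scal_{g_0}\geq\Lambda r^{-2}$ on $\Omega\cap\{|F|\leq r\}$.
\end{enumerate}
Then every complete Ricci flow on $M\times[0,T]$ with $g(0)=g_0$ has $T<r^2$.
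\end{thm}

\begin{proof}
Scale so that $r=1$. Let $t_0\in(0,\delta^4)$ be a small dimensional constant, put $\Lambda=18n/t_0$, and suppose $T\geq t_0$. By (i) and Lemma \ref{max_lem}, $\scal\geq-1$ throughout the flow.

Choose a smooth bounded map $u_0:M\to\R^m$ with $|u_0-F|\leq\frac14$ on $\Omega$, whose components are $2$-Lipschitz. Set $u(t)=P_{0,t}u_0$. By Lemma \ref{max_lem}, $|\nabla u|^2\leq4n$. For $x\in\partial\Omega$, Proposition \ref{pseudo} allows us to take $a=1/\delta$ in Lemma \ref{distance} on $[0,t_0]$. Comparing each component of $\pm(u-u_0(x))$ with $2\rho_x$, we find
$$|u(x,t)-u_0(x)|\leq C(n)\sqrt t.$$
If $t_0$ is small, then $|u|\geq\frac12$ on $\partial\Omega\times[0,t_0]$. As $F$ is essential,
\begin{equation}\label{zero}
u(\cdot,t)\text{ has a zero in }\Omega\text{ for every }t\in[0,t_0].
\end{equation}

For $t<t_0$ put $s=t_0-t$ and
$$L=\frac{9n}{s}-\frac{|u|^2}{s^2}.$$
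Since $\Box|u|^2=-2|\nabla u|^2\geq-8n$, and $2y-\frac2ny^2\leq\frac n2$ for all real $y$,
$$\Box L=\frac{2sL-9n+2|\nabla u|^2}{s^2}\leq\frac{2sL-n}{s^2}<\frac2nL^2.$$
On the other hand $\Box\,\scal\geq\frac2n\scal^2$.

For small $t_0$ we have $L<-1\leq\scal$ wherever $|u|\geq\frac12$, and in particular on $\partial\Omega$. At the points of $\Omega$ where $|u_0|\leq\frac12$, hypothesis (iii) gives $L\leq\Lambda/2<\scal$ at time zero. The maximum principle on the compact set $\Omega$ now shows that $\scal>L$ on $\Omega\times[0,t_0)$. By \eqref{zero},
$$\max_\Omega\scal_{g(t)}\geq\frac{9n}{t_0-t},$$
which contradicts the smoothness of the flow at time $t_0$.
\end{proof}

\section{Non-existence of Ricci flow under positive curvature}\label{nonexist_sect}

Let $\pi:S^7\to S^4\subset\R^5$ be the Hopf map onto the unit sphere. For $\tau\in(0,1]$, let $h_\tau$ be obtained from the unit round metric on $S^7$ by multiplying lengths along the fibres of $\pi$ by $\tau$. The fibres are totally geodesic three-spheres of curvature $\tau^{-2}$, and $\pi$ is $2$-Lipschitz for every $\tau$. For $\tau<1$, the metric $h_\tau$ is a Cheeger deformation \cite{Cheeger} of the round metric along the Hopf action, so it has positive sectional curvature.

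We start by rounding off a narrow cone over $h_\tau$.

\begin{lma}\label{model}
For each $\tau_0\in(0,1)$ there is a smooth metric
$$h=dr^2+\varphi(r)^2h_{\tau(r)}$$
on $\R^8$ with non-negative sectional curvature, for which the spheres of constant $r$ are strictly convex. Moreover, there are $c\in(0,1)$ and $r_0,r_1>0$ such that $\tau(r)=\tau_0$ and $\varphi(r)=c(r+r_0)$ for $r\geq r_1$.
\end{lma}

\begin{proof}
Let $\kappa>0$ be a lower bound for the sectional curvature of $h_\tau$ for $\tau\in[\tau_0,1]$. Begin with a smooth increasing concave function $\varphi$ that equals $r$ near $0$ and $\sqrt r$ for $r\geq4$. Let $\tau(r)$ equal $1$ for $r\leq r_2$ and decrease to $\tau_0$ on $[r_2,r_3]$, with
$$r|\tau'|+r^2|\tau''|\leq\eta.$$
This can be done for any $\eta>0$ and $r_2\geq4$ by taking $r_3$ large.

For $r\leq r_2$ the curvature is non-negative, because $\varphi''\leq0$ and $0<\varphi'\leq1$. For $r\geq r_2$ the shape operator of the spheres is $\frac1{2r}\mathrm{Id}+\frac{\tau'}\tau\Pi$, where $\Pi$ is the projection onto the Hopf fibres. It is positive for small $\eta$. For orthonormal $U,V$ tangent to a sphere, the Riccati, Gauss and Codazzi equations give
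\begin{gather*}
R(\partial_r,V,\partial_r,V)\geq\frac{1-C\eta}{4r^2},\qquad R(U,V,U,V)\geq\frac\kappa r-\frac C{r^2},\\
|R(\partial_r,V,U,V)|\leq C\eta r^{-3/2},
\end{gather*}
with $C=C(\tau_0)$. Every two-plane is spanned by vectors of the form $V$ and $\cos\theta\,\partial_r+\sin\theta\,U$. Its curvature is therefore positive once $\eta$ is small and $r_2$ is large.

Finally, modify $\varphi$ beyond $r_3$ so that it stays concave and increasing and becomes affine. In this region $\tau$ is constant and $(\varphi')^2\leq\kappa$, so the curvature remains non-negative.
\end{proof}

By reparametrising the radius, choose coordinates $y\in\R^8$ with $|y|=r$ near the origin and $|y|=r+r_0$ for $r\geq r_1$. Put $\ell=r_1+r_0$, and write $h=h_{ab}(y)\,dy^ady^b$. For $|y|\geq\ell$ we have
\begin{equation}\label{cone}
h=d|y|^2+c^2|y|^2h_{\tau_0},
\end{equation}
so the coefficients $h_{ab}$ are homogeneous of degree zero there. The smooth function $\psi=\sqrt{1+r^2}$ has positive definite Hessian with respect to $h$.

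Next we let the scale of the rounding depend on a point $x\in\R^k$, where $k\geq 1$. This creates some negative curvature, which we remove by passing to the graph of a convex function. Write $\langle x\rangle=\sqrt{1+|x|^2}$, so that $\nabla^2\langle x\rangle\geq\langle x\rangle^{-3}$. Given a smooth positive function $\e$ on $\R^k$, define on $\R^8\times\R^k$
\begin{equation}\label{metric}
\begin{gathered}
g_1=h_{ab}\big(y/\e(x)\big)\,dy^ady^b+|dx|^2,\\
z=\langle x\rangle+\e(x)\,\psi\big(y/\e(x)\big),\qquad g_0=g_1+dz^2.
\end{gathered}
\end{equation}

\begin{lma}\label{positive}
Given $h$, $k$ and $K<\infty$, there is $\eta_0>0$ such that if
$$|\nabla\log\e|+|\nabla^2\log\e|\leq K\qquad\text{and}\qquad\e(x)\leq\eta_0\langle x\rangle^{-3},$$
then $g_0$ has positive sectional curvature and is uniformly equivalent to the Euclidean metric. Its coefficients satisfy
\begin{equation}\label{C1}
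|\partial g_0|\leq C+\frac{C}{|y|+\e(x)}.
\end{equation}
\end{lma}

\begin{proof}
Constants may depend on $h$, $k$ and $K$, but not on $\eta_0\leq1$. We have $|\nabla\e|+|\nabla^2\e|\leq C\e$. The matrix $(h_{ab})$ and its inverse are bounded, as are $\partial\psi$ and $\psi-y\cdot\partial\psi$, while $|\partial h_{ab}|+|\partial^2\psi|\leq C/(1+|y|)$. These facts give $|dz|\leq C$, the uniform equivalence, and \eqref{C1}.

Let $H$ be the Hessian of $z$ with respect to $g_1$. The Gauss equation for the graph of $z$ reads
\begin{equation}\label{Gauss}
R_{g_0}(X,Y,X,Y)=R_{g_1}(X,Y,X,Y)+\frac{H(X,X)H(Y,Y)-H(X,Y)^2}{1+|dz|_{g_1}^2}.
\end{equation}

Consider first the region where $\varrho:=|y|>\ell\e(x)$. There $g_1$ is the product of the cone \eqref{cone} with $\R^k$, so it is non-negatively curved. Moreover $z=\langle x\rangle+q(\varrho,\e(x))$, where
$$q(\varrho,\e)=\sqrt{\e^2+(\varrho-r_0\e)^2}.$$
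The function $q$ is convex, with $q_\varrho>0$, $q_{\varrho\varrho}>0$ and $|q_\e|\leq C$. We have
$$H=\big(\nabla^2\langle x\rangle+q_\e\nabla^2\e\big)+(\varrho,\e)^*D^2q+q_\varrho\nabla^2\varrho.$$
For small $\eta_0$ the first term is at least $\frac12\langle x\rangle^{-3}|dx|^2$. The other two are non-negative, and their sum is positive on non-zero vectors with $dx=0$. Thus $H>0$, and \eqref{Gauss} gives positive curvature.

Now consider a point $(y_0,x_0)$ with $|y_0|\leq\ell\e_0$, where $\e_0=\e(x_0)$. Multiply the metrics by $\e_0^{-2}$ and the function $z$ by $\e_0^{-1}$, and use the coordinates $\hat y=y/\e_0$ and $\hat x=(x-x_0)/\e_0$. At $\hat x=0$, the function $\e/\e_0$ has value $1$, gradient $O(\e_0)$ and Hessian $O(\e_0^2)$. Use indices $a,b,c,d$ for $\hat y$ and $i,j$ for $\hat x$. At the point in question, the rescaled $g_1$ and $z$ satisfy
\begin{gather*}
R_{abcd}=(R_h)_{abcd}+O(\e_0^2),\qquad R_{abci}=O(\e_0),\qquad R_{aibj},R_{abij}=O(\e_0^2),\\
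H_{ab}=(\nabla_h^2\psi)_{ab}+O(\e_0),\qquad H_{ai}=O(\e_0),\\
H_{ij}=\e_0(\nabla^2\langle x\rangle)_{ij}(x_0)+O(\e_0^2).
\end{gather*}
Curvature components with three or four $\hat x$ indices vanish, because the slices of constant $y$ are flat and totally geodesic.

Put $\lambda=\e_0\langle x_0\rangle^{-3}$, so that $\e_0^2\leq\eta_0\lambda$, and measure tensors with the inner product $Q=h+\lambda|d\hat x|^2$. Every error term above then has norm at most $C\sqrt{\eta_0}$. Since $\nabla^2_h\psi$ is uniformly positive on $\{|\hat y|\leq\ell\}$, we get $H\geq C^{-1}Q$ for small $\eta_0$. As $h$ is non-negatively curved, the right-hand side of \eqref{Gauss} is at least
$$\big(C^{-1}-C\sqrt{\eta_0}\big)\,|X\wedge Y|_Q^2.$$
This is positive for linearly independent $X,Y$ if $\eta_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Let $k=n-8\geq1$. Choose $\tau_0$ so that
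\begin{equation}\label{tau0}
\tau_0^{-2}-1\geq450\,\Lambda(n),
\end{equation}
and take $h$ from Lemma \ref{model}. Let $x_j=(4^j,0,\dots,0)\in\R^k$, and let $\zeta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Define
$$\e(x)=\eta_0\langle x\rangle^{-3}\exp\Big(-\sum_{j\geq1}j\,\zeta\big(|x-x_j|/j\big)\Big).$$
The terms of the sum have disjoint supports, and the first two derivatives of $\log\e$ are bounded independently of $\eta_0$. For small $\eta_0$, Lemma \ref{positive} shows that the metric $g_0$ in \eqref{metric} satisfies (a) and (b).

To prove (c), we apply Theorem \ref{lifespan}, for each large $j$, to the topological ball
$$\Omega_j=\{|y|\leq1,\ |x-x_j|\leq j\}.$$
Choose a smooth non-decreasing function $\chi$ with $\chi=0$ on $[0,\ell]$, $\chi(s)=cs$ for $s\geq2\ell$, and $\chi(s)\leq cs$, $\chi'(s)\leq3c$ for all $s$. Fix a unit vector $e\in\R^5$, put $s_j=c\ell\,\e(x_j)$, and define $F_j:\R^n\to\R^5\times\R^k$ by
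\begin{equation}\label{Fj}
6F_j(y,x)=\Big(\e(x)\,\chi\big(|y|/\e(x)\big)\,\pi(y/|y|)-4s_je,\ x-x_j\Big).
\end{equation}
The first component is constant outside the conical region. With respect to $g_1$, its derivative in the $y$ directions has norm at most $3$, by \eqref{cone}. Its derivative in the $x$ directions is at most $8c\ell|\nabla\e|$, which is less than $1$ if $\eta_0$ is small. Since $g_0\geq g_1$, the map $F_j$ is $1$-Lipschitz. We take $r=s_j/6$, which tends to zero as $j\to\infty$.

On $\partial\Omega_j$ we have $|y|+\e(x)\geq\frac18e^j\e(x_j)$, where $e^j$ denotes the exponential. By \eqref{C1} and the positivity of the curvature, all points of $\partial\Omega_j$ are regular at scale $C^{-1}e^j\e(x_j)$, with $C$ independent of $j$. This exceeds $r$ for large $j$, so hypothesis (i) holds.

On the part of $\partial\Omega_j$ where $|x-x_j|=j$, the second component of \eqref{Fj} has norm $j$. On the part where $|y|=1$, the first component is $c\,\pi(y)-4s_je$ for large $j$. This gives (ii). It also shows that the linear homotopy from $6F_j$ to
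$$(y,x)\mapsto\big(|y|\,\pi(y/|y|),\ x-x_j\big)$$
has no zeros on $\partial\Omega_j$. The boundary values of this last map represent the $k$-fold suspension $S^{7+k}\to S^{4+k}$ of $\pi$. That suspension is not null-homotopic: its mapping cone is $\Sigma^k\mathbb{HP}^2$, on whose cohomology the Steenrod square $Sq^4$ is non-zero. Hence $F_j$ is essential on $\Omega_j$.

It remains to check (iii). Suppose $|F_j(y,x)|\leq r$. Then $|x-x_j|\leq s_j$, so $\e(x)\leq\frac43\e(x_j)$ for large $j$. Also
$$3s_j\leq\e(x)\,\chi(|y|/\e(x))\leq5s_j.$$
The lower bound forces $|y|>2\ell\e(x)$, and the upper bound then reads $c|y|\leq5s_j$. A plane tangent to a Hopf fibre at this point has $g_1$-curvature $(\tau_0^{-2}-c^2)/(c|y|)^2$. Since $dz$ vanishes on the plane, \eqref{Gauss} shows that its $g_0$-curvature is no smaller. All other sectional curvatures are positive, so by \eqref{tau0},
$$\scal_{g_0}\geq\frac{2(\tau_0^{-2}-1)}{25s_j^2}=\frac{\tau_0^{-2}-1}{450\,r^2}\geq\Lambda r^{-2}.$$

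By Theorem \ref{lifespan}, a complete Ricci flow on $[0,T]$ starting from $g_0$ would have $T<s_j^2/36$ for all large $j$. This is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed_cor}]
Choose $\tau_0$ as in \eqref{tau0} with $n=8$. For a small constant $\e>0$, take two copies of the metric $h_{ab}(y/\e)\,dy^ady^b$ on $\Omega=\{|y|\leq1\}$. Near the boundary this is the cone \eqref{cone}. Join the copies by a fixed warped product $d\varrho^2+\varphi(\varrho)^2h_{\tau_0}$, where $\varphi$ is concave and symmetric with $|\varphi'|\leq c$. The resulting metrics on $S^8$ are non-negatively curved and uniformly equivalent as $\e\to0$.

Let $F$ be given by the first component of \eqref{Fj}, with $c\ell\e$ in place of $s_j$. Extend it as $\frac16(\varphi\pi-4c\ell\e e)$ over the warped product and symmetrically over the second copy. The preceding proof, with $k=0$, verifies the hypotheses of Theorem \ref{lifespan} for $r=c\ell\e/6$. The maximal existence time is therefore $O(\e^2)$.
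\end{proof}

For Theorem \ref{low_thm} we need only the case $m=1$. A function is essential on a connected set $\Omega$ as soon as it has no zeros on $\partial\Omega$ and takes both signs there.

\begin{proof}[Proof of Theorem \ref{low_thm}]
Fix a small $\eta>0$. Since $\int^\infty dr/r$ diverges, there are sequences $p_j<q_j<p_{j+1}$ tending to infinity, and a smooth function $\omega\geq0$ on $[0,\infty)$ with $r|\omega'|+r^2|\omega''|\leq\eta$, such that
$$\omega=0\ \text{ on }[0,3]\text{ and on }[p_j-1,p_j+1],\qquad\omega\geq j\ \text{ on }[q_j-1,q_j+1].$$

For (a), let $f_0$ be smooth, concave and non-decreasing, equal to $\sin r$ near $0$ and constant for $r\geq2$. Take $g_0=dr^2+f^2g_{S^{n-1}}$ with $f=f_0e^{-\omega}$. The eigenvalues of the curvature operator are $K_1=-f''/f$ and $K_2=(1-(f')^2)/f^2$. They satisfy $-C\eta\leq K_1\leq C$ and $K_2\geq C^{-1}e^{2\omega}$, with $C$ independent of small $\eta$. Given $\e<0$, the tensor in \eqref{pinch} therefore has positive curvature operator if $\eta$ is small. For $n\geq4$ the isotropic curvatures are at least $\min\{4K_2,2K_1+2K_2\}\geq C^{-1}\scal$.

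For (b), take
$$g_0=dr^2+a^2g_{S^{n-3}}+f^2g_{S^2},\qquad a=r(1+r^2)^{-1/4},\qquad f=e^{-\omega}.$$
The eigenvalues of the Ricci tensor are
\begin{gather*}
-(n-3)\frac{a''}a-2\frac{f''}f,\qquad -\frac{a''}a+(n-4)\frac{1-(a')^2}{a^2}-2\frac{a'f'}{af},\\
\frac{1-(f')^2}{f^2}-\frac{f''}f-(n-3)\frac{a'f'}{af}.
\end{gather*}
We have $-a''/a\geq\frac1{4(1+r^2)}$, $0<a'\leq1$ and $a'/a\leq1/r$. Thus all three are positive for small $\eta$.

In both cases the Ricci curvature is bounded below, and the points with $r=p_j$ are regular at a scale independent of $j$. The function $F=r-q_j$ is essential on $\{p_j\leq r\leq p_{j+1}\}$, and $\scal\geq C^{-1}e^{2j}$ where $|F|\leq1$. By Theorem \ref{lifespan}, any complete flow has $T\leq Ce^{-2j}$ for all large $j$, which is impossible.
\end{proof}

\section{Existence of Ricci flow under PIC1}\label{exist_sect}

Throughout this section $(M^n,g_0)$ is as in Theorem \ref{exist_thm}, and $p\in M$ is fixed. We use two known estimates. The first is global.

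\begin{prop}[{\cite[Theorems 1 and 2]{BCRW}}]\label{global}
For $n\geq4$ and $v>0$ there are $C,\tau>0$ with the following property. Let $(N^n,g)$ be closed, with all unit balls of volume at least $v$ and with $R_g+\e I\in\CPICo$ for some $\e\in[0,1]$. Then its Ricci flow exists on $[0,\tau]$ and satisfies $R_{g(t)}+C\e I\in\CPICo$.
\end{prop}

The second is local. It extends a three-dimensional result of \cite{ST1}.

\begin{prop}[{\cite[Section 3]{Lai}; see also \cite{Hochard}}]\label{local}
For $n\geq4$ and $v>0$ there are $C,v'>0$ and $\tau(v)\in(0,\frac14)$ with the following property. Let $g(t)$, $t\in[0,T]$, be a Ricci flow on a closed $n$-manifold with $R_{g(t)}+I\in\CPICo$ and $\Vol\, B_0(x,1)\geq v$. Then for $0<t\leq\min\{T,\tau(v)\}$,
$$|R_{g(t)}|\leq C/t\ \text{ on }B_t(x,\tfrac12),\qquad\Vol\, B_t(x,1)\geq v'.$$
\end{prop}

We approximate $M$ by doubles of convex sets, as in \cite{CRW}. Smoothing results of the following kind also appear in \cite{Schlichting,Chow}.

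\begin{lma}\label{double}
For each compact $K\subset M$ there is $D<\infty$ such that, for every $\e>0$, a neighbourhood of $K$ is isometric to an open subset of a closed manifold $(N,g)$ with diameter at most $D$ and $R_g+\e I\in\CPICo$.
\end{lma}

\begin{proof}
Let $b$ be the supremum of the Busemann functions of the rays from $p$. It is a convex $1$-Lipschitz exhaustion function with $b(p)=0$ \cite{CG}. Choose $A>1$ with $b<A-1$ on $K$.

Suppose $b(x)=A$, and let $v$ be the final velocity of a unit speed minimising geodesic from $p$ to $x$. By convexity, every subgradient $v'$ of $b$ at $x$ satisfies $\langle v,v'\rangle\geq A/d(p,x)$. The convolution smoothings $b_\eta$ of $b$ \cite{GW} converge uniformly to $b$ on compact sets, with $\nabla^2b_\eta\geq-o(1)$ as $\eta\to0$. Up to a small error, the gradient of such a smoothing is an average of nearby gradients. By compactness, a sufficiently fine fixed smoothing $\xi$ of $d(p,\cdot)$ therefore satisfies
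$$\langle\nabla\xi,\nabla b_\eta\rangle\geq c>0$$
on a fixed neighbourhood of $\{b=A\}$, for all small $\eta$. Cut off $\xi$ so that it vanishes near $K$.

For small $\lambda>0$, the metric $g'=e^{2\lambda\xi}g_0$ has $R_{g'}+\frac\e2I\in\CPICo$ on $\{b\leq A+1\}$. If $\eta$ is then chosen small, $\Omega=\{b_\eta\leq A\}$ has smooth strictly convex boundary for $g'$. Every point of $\Omega$ lies in the totally convex set $\{b\leq A-o(1)\}\subset\Omega$, or is joined to it within $\Omega$ by a short flow line of $-\nabla\xi$. Hence the intrinsic diameter of $\Omega$ is bounded independently of $\e$.

Near $\partial\Omega$ write $g'=ds^2+g_s$, where $s$ is the distance to the boundary. Let $\II>0$ be the second fundamental form of the level sets. Choose a smooth even convex function $\sigma_1$, equal to $|s|$ for $|s|\geq1$, with $\sigma_1''$ non-increasing on $[0,\infty)$. For small $\theta>0$ put $\sigma(s)=\theta\sigma_1(s/\theta)$, so that
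\begin{equation}\label{sigma}
0\leq1-\sigma'\leq\min\{1,\theta\sigma''\}\qquad\text{for }s\geq0.
\end{equation}
Give the double $N$ of $\Omega$ the smooth metric $g$ that equals $ds^2+g_{\sigma(s)}$ for $|s|\leq\theta$ and $g'$ elsewhere.

By symmetry we need only consider $0\leq s\leq\theta$. Identify the tangent space isometrically with that of $g'$ at level $\sigma(s)$. Write the unit bivector of a PIC1 section as $\alpha+\partial_s\wedge\beta$, with $\alpha$ and $\beta$ tangential, and put $\gamma=\alpha+\sigma'\partial_s\wedge\beta$. By the Gauss, Codazzi and Riccati equations, the complex sectional curvature of the section for $g$ is
$$R_{g'}(\gamma,\bar\gamma)+(1-(\sigma')^2)(\Lambda^2\II)(\alpha,\bar\alpha)+\sigma''\,\II(\beta,\bar\beta).$$
The middle term is non-negative. Using \eqref{sigma}, the sum is at least
$$-\frac\e2-C(1-\sigma')|\beta|+C^{-1}\sigma''|\beta|^2\geq-\frac\e2-C'\theta,$$
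with $C$ and $C'$ independent of $\theta$. It remains to take $\theta$ small.
\end{proof}

The manifold $M$ may collapse at infinity. The next lemma says that non-collapsed points can nevertheless be found in every direction, and it is the key to completeness.

\begin{lma}\label{thick}
There is $v>0$ such that for every $x\in M$ with $d:=d(p,x)\geq400$, there is $q\in M$ with
$$d(q,x)\leq d/3\qquad\text{and}\qquad\Vol\, B(q,1)\geq v.$$
\end{lma}

\begin{proof}
The function $f=\frac12d(x,\cdot)^2$ satisfies $f''\leq1$ along unit speed geodesics. Its gradient flow $\Phi_s$, $s\geq0$, is therefore jointly continuous and $e^s$-Lipschitz; see \cite{Petrunin}. Along each flow line, $f$ has right derivative $|\nabla f|^2$. Applying the Lipschitz bound to two nearby points of one flow line shows that $e^{-s}|\nabla f|$ is non-increasing along it. Put $\Phi=\Phi_{\log4}$. As $f$ does not decrease along the flow, $\Phi$ is properly homotopic to the identity.

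Let $p'$ be the point at distance $1$ from $p$ on a minimising geodesic to $x$, and let $\eta=1/200$. If $d(y,p')\leq\eta$, then $l=d(y,p)$ lies in $[1-\eta,1+\eta]$ and $d(x,y)\leq d-1+\eta$. From $f(p)\leq f(y)+l|\nabla f|(y)+l^2/2$ we obtain
$$|\nabla f|(y)\geq(1-2\eta)d-2\geq(1-3\eta)d.$$
If $\Phi(q)=y$, it follows that $|\nabla f|(\Phi_s(q))\geq\frac14e^s(1-3\eta)d$ for $s\leq\log4$. Integrating the square of this inequality gives
\begin{equation}\label{near}
d(x,q)^2\leq d^2-\tfrac{15}{16}(1-3\eta)^2d^2\leq d^2/9.
\end{equation}

Since $p'$ lies in a fixed compact set, there is $r_0\in(0,\eta)$, independent of $x$, such that normal coordinates on the closed ball $D$ of radius $r_0$ about $p'$ are $2$-bi-Lipschitz. Let $X=\Phi^{-1}(D)$, which is compact, and let $r=r_0/100$. By \eqref{near}, it suffices to find $q\in X$ with $\Vol\, B(q,r)\geq c(n)r^n$.

We use Guth's width theorem \cite{Guth}, in the form for compact metric spaces proved in \cite{LLNR,Papasoglu}: if every $r$-ball has $n$-dimensional Hausdorff measure less than $c(n)r^n$, then the Urysohn $(n-1)$-width is at most $r$. So if there is no such $q$, then $X$ has a finite open cover $\{U_i\}$ of multiplicity at most $n$ by sets of diameter at most $2r$. Take points $q_i\in U_i$ and a subordinate partition of unity $\theta_i$. In the coordinates on $D$, the map $\Psi=\sum\theta_i\Phi(q_i)$ is within $16r<r_0/4$ of $\Phi$, and its image lies in finitely many simplices of dimension at most $n-1$.

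Let $\chi:D\to[0,1]$ be continuous, equal to $1$ on $B(p',r_0/2)$ and to $0$ near $\partial D$. Replace $\Phi$ on $X$ by $\Phi+\chi(\Phi)(\Psi-\Phi)$. The new map from $M$ to itself is still properly homotopic to the identity, so it has degree one modulo two and is surjective. But any value that it takes in $B(p',r_0/4)$ is a value of $\Psi$, and these do not fill that ball. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist_thm}]
Take $v$ from Lemma \ref{thick}, decreased if necessary so that $\Vol\, B_{g_0}(p,1)\geq v$. Let $T=\tau(v)$ be the time in Proposition \ref{local}.

Fix $j\geq2$, and apply Lemma \ref{double} to the closed ball of radius $j$ about $p$. Run the Ricci flow from the resulting closed manifold. As long as $t\leq T$ and $R_{g(t)}+I\in\CPICo$, the diameter is at most $C(n)D$, and $\Vol\, B_t(p,1)\geq v'$ by Proposition \ref{local}. Volume comparison then bounds the volume of every unit ball from below, independently of $\e$ and $t$. We can therefore apply Proposition \ref{global} repeatedly, and the number of steps needed to reach time $T$ does not depend on $\e$. For small enough $\e$ we obtain a Ricci flow $(N_j,g_j(t))$, $t\in[0,T]$, with
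\begin{equation}\label{approx}
g_j(0)=g_0\ \text{ on }B_{g_0}(p,j),\qquad R_{g_j(t)}+j^{-1}I\in\CPICo.
\end{equation}
In particular, distances increase by a factor at most $e^{(n-1)T/j}$.

Let $y\in B_{g_0}(p,A)$. For large $j$ we have $d_{g_j(t)}(p,y)\leq2A$, so the volume of $B_{g_j(t)}(y,1)$ is at least some $v_A>0$ for all $t\in[0,T]$. Proposition \ref{local}, applied from time $\max\{0,t-\tau(v_A)\}$, gives $|R_{g_j(t)}|\leq C_A/t$ on $B_{g_j(t)}(y,\frac12)$. The initial metrics agree near $y$. Chen's local estimate \cite[Corollary 3.2]{Chen} and the local derivative estimates \cite[Theorem 14.16]{ChowII} therefore bound the curvature and all its derivatives on compact subsets of $M\times[0,T]$, uniformly in $j$. A subsequence converges smoothly locally to a weakly PIC1 Ricci flow $g(t)$ on $M\times[0,T]$, with $g(0)=g_0$.

To prove completeness, let $d=d_{g_0}(p,x)\geq400$, take $q$ from Lemma \ref{thick}, and let $j\geq10d$. By Proposition \ref{local}, $|R_{g_j(t)}|\leq C/t$ on the $g_j(t)$-balls of radius $\sqrt t$ about both $p$ and $q$, with $C$ independent of $x$ and $j$. The distance estimate \cite[Lemma 8.3(b)]{Perelman} needs curvature bounds only near the two endpoints, so
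$$d_{g_j(t)}(p,q)\geq d_{g_0}(p,q)-C\sqrt t\geq\tfrac23d-C.$$
Consequently
$$d_{g_j(t)}(p,x)\geq d_{g_j(t)}(p,q)-d_{g_j(t)}(q,x)\geq\tfrac23d-C-\tfrac13e^{(n-1)T/j}d.$$
Letting $j\to\infty$, every curve in $M$ from $p$ to $x$ has $g(t)$-length at least $\frac13d_{g_0}(p,x)-C$. Hence $g(t)$ is complete.
\end{proof}

\appendix

\section{Monotonicity of entropy on complete Ricci flows}\label{entropy_app}

Here we prove Proposition \ref{entropy}. Perelman's computation cannot be cut off directly, because \eqref{cutoff} bounds $\Box\phi_A$ from one side only. Instead we write $\F$ as a supremum over functions, and evolve those functions forwards in time. This is akin to the dual side of the optimal transport approach of Topping \cite{ToppingL} and Lott \cite{Lott}.

By Lemma \ref{max_lem}, the scalar curvature is bounded below throughout the flow, so $w$ is bounded. Put $\sigma=\sigma_1+t_1-t$. For $\e\geq0$ and a smooth function $h$, define
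\begin{align*}
Y_\e[h]&=2\sigma\Delta h+|\nabla h|^2-(\sigma^2+\e)\,\scal+\tfrac n2\sigma,\\
G_\e(t)&=\sigma^2\F(t)+\e\int\scal\cdot w-\tfrac n2\sigma\ \in(-\infty,\infty].
\end{align*}

\begin{lma}\label{dual}
If $|\nabla h|$ is bounded and $Y_\e[h]$ is bounded above at time $t\leq t_1$, then $-\int Y_\e[h]\,w\leq G_\e(t)$. For $t<t_1$, the supremum of the left-hand side over $h\in C_c^\infty(M)$ equals $G_\e(t)$.
\end{lma}

\begin{proof}
Integration by parts gives
$$\int\phi_A\big(-2\sigma\Delta h-|\nabla h|^2\big)w=\int\phi_A\big(2\sigma\langle\nabla h,\nabla w\rangle-|\nabla h|^2w\big)+O(A^{-1}).$$
The bracket on the right is at most $4\sigma^2|\nabla\sqrt w|^2$, so the first claim follows from Fatou's lemma.

For the second, take $h=\sigma(\log w-\eta\, d_t(x,\cdot)+k)_+$, with $x\in M$ fixed and $\eta,k>0$. This function is Lipschitz, and has compact support because $w$ is bounded. It satisfies
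$$\int\big(2\sigma\langle\nabla h,\nabla w\rangle-|\nabla h|^2w\big)=\sigma^2\int_{\{h>0\}}\big(|\nabla\log w|^2-\eta^2\big)w.$$
Approximate $h$ in $W^{1,2}$ by smooth functions, and let $k\to\infty$ and $\eta\to0$.
\end{proof}

\begin{lma}\label{Gmono}
The function $G=G_0$ is finite and non-decreasing on $[0,t_1]$.
\end{lma}

\begin{proof}
Let $s<t_1$, $\e>0$, $h_0\in C_c^\infty(M)$ and $h(t)=P_{s,t}h_0$. Then $|\nabla h|$ is bounded, and
$$\Box\Delta h=2\langle\Ric,\nabla^2h\rangle,\qquad\Box|\nabla h|^2=-2|\nabla^2h|^2,\qquad\Box\,\scal=2|\Ric|^2.$$
Thus $Y=Y_\e[h]$ satisfies
$$\Box Y=-2\big|\sigma\Ric-\nabla^2h-\tfrac12g\big|^2-2\e|\Ric|^2\leq-\tfrac2n\big(Z^2+\e\,\scal^2\big),$$
where $Z=\sigma\,\scal-\Delta h-\frac n2$. We can also write
$$Y=-2\sigma Z+(\sigma^2-\e)\,\scal+|\nabla h|^2-\tfrac n2\sigma,$$
so $\Box Y\leq C-cY^2$ for some $c>0$. As $Y(s)$ is bounded above, Lemma \ref{max_lem} shows that $Y$ is bounded above and that $Y(t)\leq P_{s,t}Y(s)$. Integrating against $w(t)$, we get
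$$-\int Y(s)\,w(s)\leq-\int Y(t)\,w(t)\leq G_\e(t).$$
By Lemma \ref{dual}, $G_\e(s)\leq G_\e(t)$ for $s<t\leq t_1$. Taking $t=t_1$ shows that $\F$ and $\int|\scal|\,w$ are bounded on $[0,t_1]$. We may therefore let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
For $\eta>0$ let $\theta(w)=-w\log(1+w/\eta)$. On the range of $w$,
$$-C_\eta w\leq\theta\leq0,\qquad0\leq-\theta''\leq\frac1w,\qquad\theta-w\theta'=\frac{w^2}{w+\eta}.$$
Because $\theta\leq0$, the one-sided bound \eqref{cutoff} is enough to give
\begin{align*}
-\frac d{dt}\int\phi_A\theta(w)&=\int\Big(-\theta\,\Box\phi_A+\phi_A\big(-\theta''|\nabla w|^2+(\theta-w\theta')\,\scal\big)\Big)\\
&\leq C_\eta A^{-2}+\int\phi_A\Big(\frac{|\nabla w|^2}w+\frac{w^2}{w+\eta}\,\scal\Big).
\end{align*}
Integrate in time and let $A\to\infty$. Since $w$ has unit mass,
$$\int\theta(w)=\log\eta-\int w\log(w+\eta).$$
Letting $\eta\to0$, we obtain
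\begin{equation}\label{Sineq}
\Ent(0)\leq\Ent(t_1)+\int_0^{t_1}\F\,dt.
\end{equation}
Now $\F=G\sigma^{-2}+\frac n2\sigma^{-1}$ and $\frac d{dt}\sigma^{-1}=\sigma^{-2}$. Write $\sigma_0=\sigma_1+t_1$. Integration by parts and Lemma \ref{Gmono} give
$$\int_0^{t_1}\F\,dt\leq\frac{G(t_1)}{\sigma_1}-\frac{G(0)}{\sigma_0}+\frac n2\log\frac{\sigma_0}{\sigma_1}.$$
Since $\W=G/\sigma+\Ent-\frac n2\log(4\pi\sigma)-\frac n2$, this inequality and \eqref{Sineq} prove the proposition.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bamler} R.~H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{BCRW} R.~H. Bamler, E. Cabezas-Rivas and B. Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. \textbf{217} (2019).

\bibitem{CRW} E. Cabezas-Rivas and B. Wilking, \emph{How to produce a Ricci flow via Cheeger--Gromoll exhaustion}, J. Eur. Math. Soc. \textbf{17} (2015).

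\bibitem{ChauMartens} A. Chau and A. Martens, \emph{Pseudolocality and completeness for nonnegative Ricci curvature limits of 3D singular Ricci flows}, arXiv:2307.08088.

\bibitem{Cheeger} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. \textbf{8} (1973).

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972).

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

\bibitem{ChengZhang} L. Cheng and Y. Zhang, \emph{Pseudolocality and uniqueness of Ricci flow on almost Euclidean noncompact manifolds}, arXiv:2112.07818.

\bibitem{ChowII} B. Chow et al., \emph{The Ricci flow: techniques and applications. Part II}, Math. Surveys Monogr. \textbf{144}, Amer. Math. Soc., 2008.

\bibitem{Chow} T.-K.~A. Chow, \emph{Positivity of curvature on manifolds with boundary}, Int. Math. Res. Not. (2022).

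\bibitem{DLSST} A. Deruelle, M.-C. Lee, F. Schulze, M. Simon and P.~M. Topping, \emph{PIC1 pinched manifolds are flat or compact}, arXiv:2603.22086.

\bibitem{GT} G. Giesen and P.~M. Topping, \emph{Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations \textbf{36} (2011).

\bibitem{GW} R.~E. Greene and H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979).

\bibitem{Guth} L. Guth, \emph{Volumes of balls in Riemannian manifolds and Uryson width}, J. Topol. Anal. \textbf{9} (2017).

\bibitem{Hochard} R. Hochard, \emph{Th\'eor\`emes d'existence en temps court du flot de Ricci pour des vari\'et\'es non-compl\`etes, non-\'effondr\'ees, \`a courbure minor\'ee}, PhD thesis, Universit\'e de Bordeaux, 2019.

\bibitem{HuangPeng} S. Huang and Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

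\bibitem{Lai} Y. Lai, \emph{Ricci flow under local almost non-negative curvature conditions}, Adv. Math. \textbf{343} (2019).

\bibitem{Lai3D} Y. Lai, \emph{Producing 3D Ricci flows with nonnegative Ricci curvature via singular Ricci flows}, Geom. Topol. \textbf{25} (2021).

\bibitem{LT} M.-C. Lee and P.~M. Topping, \emph{Manifolds with PIC1 pinched curvature}, arXiv preprint (2022).

\bibitem{LLNR} Y. Liokumovich, B. Lishak, A. Nabutovsky and R. Rotman, \emph{Filling metric spaces}, Duke Math. J. \textbf{171} (2022).

\bibitem{Lott} J. Lott, \emph{Optimal transport and Perelman's reduced volume}, Calc. Var. Partial Differential Equations \textbf{36} (2009).

\bibitem{Papasoglu} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

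\bibitem{Petrunin} A. Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surv. Differ. Geom. \textbf{11} (2007).

\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. \textbf{36} (1992).

\bibitem{Schlichting} A. Schlichting, \emph{Gluing Riemannian manifolds with curvature operators at least $\kappa$}, arXiv:1210.2957.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).

\bibitem{ST1} M. Simon and P.~M. Topping, \emph{Local control on the geometry in 3D Ricci flow}, J. Differential Geom. \textbf{122} (2022).

\bibitem{ST2} M. Simon and P.~M. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. \textbf{25} (2021).

\bibitem{SW} P. Souplet and F.~B. Weissler, \emph{Self-similar subsolutions and blowup for nonlinear parabolic equations}, J. Math. Anal. Appl. \textbf{212} (1997).

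\bibitem{ToppingL} P.~M. Topping, \emph{$\mathcal{L}$-optimal transportation for Ricci flow}, J. Reine Angew. Math. \textbf{636} (2009).

\bibitem{ToppingICM} P.~M. Topping, \emph{Ricci flows with unbounded curvature}, arXiv:1408.6866.

\bibitem{ToppingPIC1} P.~M. Topping, \emph{Ricci flow and PIC1}, Surv. Differ. Geom. \textbf{27} (2024).

\bibitem{Wang} B. Wang, \emph{The local entropy along Ricci flow. Part A: the no-local-collapsing theorems}, Camb. J. Math. \textbf{6} (2018).

\end{thebibliography}

\end{document}
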